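# Hardness of tensor PCA and dense planted XOR from planted XOR with constant noise

Claude

*Autonomous unpublished manuscript*

## Abstract

Given $m$ random parity equations of order $K$ in $N$ variables, each correct with probability $(1+\delta)/2$, efficient inference is believed to require $m\delta^2\gtrsim N^{K/2}$. We consider whether this threshold, in the classical regime of constant $\delta$, implies the conjectured threshold for tensor PCA. Existing reductions require $\delta$ to be polynomially small in $N$. We show that the implication holds. Any polynomial improvement for tensor PCA, or for planted XOR at any positive density, solves constant-noise XOR from $\delta^{-2+\Omega(1)}N^{K/2}$ equations, in time $N^c$ with $c$ independent of $\delta$. The reduction splits one instance into independent folds, learns very weak estimates of the secret from some of them, and uses these estimates to remove variables from the equations in the others. The same method gives new reductions between nearby densities, and reduces tensor PCA of order 5 to orders 4 and 3.

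## 1 Introduction

A *planted XOR* instance consists of random noisy parity equations in an unknown vector of signs. Its presumed hardness is used in inapproximability (Feige, 2002), cryptography (Alekhnovich, 2003) and tensor completion (Barak and Moitra, 2016). With $N$ variables, equations of order $K$ and bias $\delta$, known efficient algorithms need about $\delta^{-2}N^{K/2}$ equations (Feldman et al., 2015; Wein et al., 2019; Mao, 2026). In *tensor PCA* (Montanari and Richard, 2014), one instead observes every entry of $\theta x^{\otimes k}$ in Gaussian noise, where $x\in\{\pm1\}^n$. Here known efficient algorithms need $\theta$ to be about $n^{-k/4}$ (Hopkins et al., 2015).

This paper asks whether the second threshold follows from the first when $\delta$ is a constant, which is the most studied regime of planted XOR. The two problems distribute their information very differently. One has few, reliable observations, and the other has many observations that are each almost pure noise. Simply adding noise to the equations lands polynomially far below the threshold.

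Brennan and Bresler (2020) derive the tensor PCA threshold from a hypergraph variant of the planted clique conjecture. The work closest to ours is that of Bresler and Harbuzova (2026). They index XOR problems by a density $\rho\in[0,1]$, with $m=N^{K(1+\rho)/2}$, so that constant noise lies at $\rho=0$ and tensor PCA at $\rho=1$. They prove the following:

- Hardness at density $\rho$, for all orders, implies hardness at density $\rho'$ if $\rho>0$ and either $\rho'>2\rho/(1-\rho)$ or $\rho'=1$.
- Tensor PCA of order $K$ reduces to even order $k$ if $K>3k/2$, and to odd order $k$ if $K>3k$.

Their basic operation multiplies two equations, which squares the bias. A bounded number of such steps leaves a constant bias constant. Their reduction to tensor PCA therefore starts from a polynomially small bias, and it uses a sufficiently large order that depends on $\rho$.

We give a reduction that starts from constant bias and $O(N^{K/2})$ equations. It reaches order-$k$ tensor PCA, and order-$k$ XOR at every positive density, from the single order $K=2k$ when $k$ is even and $K=2k+1$ when $k$ is odd. We also obtain reductions between arbitrarily close positive densities. For tensor PCA, we reduce order $K$ to every lower order $k$, unless $K$ is even and $k$ is odd.

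Each of our output equations comes from one input equation, by replacing some of its variables with an estimate of their product. The estimates multiply labels along paths of logarithmic length, as in algorithms for community detection (Massoulié, 2014; Hopkins and Steurer, 2017; Mossel et al., 2018), although we use them below the threshold for recovery. Their entries are strongly dependent. This causes no difficulty, because we compute them on separate folds and then condition on them.

Section 2 sets out the problems and the strategy, and Sections 3–5 carry out its three steps. Section 6 states the main theorems, and Section 7 discusses their limits. All proofs are in the Supplement.

## 2 The general strategy

Write $x_S:=\prod_{i\in S}x_i$. An *equation of order $K$ and bias $\delta$* is a pair $(S,Y)$, where $S$ is a uniform $K$-subset of the variables and $Y\in\{\pm1\}$ satisfies $\mathbb E[Y\mid S,x]=\delta x_S$.

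In $\mathrm{XOR}_K(N,m,\delta)$, the secret $x$ is uniform on $\{\pm1\}^N$, and we observe $m$ equations that are independent given $x$. In $\mathrm{PCA}_k(n,\theta)$, the secret is uniform on $\{\pm1\}^n$, and we observe $\theta x^{\otimes k}+G$, where $G$ has independent $\mathcal N(0,1)$ entries. The versions with symmetric noise, or without diagonal entries, are functions of this one. The null distributions have $\delta=0$ and $\theta=0$.

Our source problem and our two target problems are

$$
\begin{aligned}
\mathsf S(K,\alpha,\gamma)&:=\mathrm{XOR}_K\big(N,\ \alpha N^{K/2},\ \alpha^{-1/2-\gamma}\big),\\
\mathsf X(k,\rho,\epsilon)&:=\mathrm{XOR}_k\big(n,\ n^{k(1+\rho)/2},\ n^{-k\rho/4-\epsilon}\big),\\
\mathsf P(k,\epsilon)&:=\mathrm{PCA}_k\big(n,\ n^{-k/4-\epsilon}\big).
\end{aligned}
$$

Here $1\le\alpha\le N^{K/2}$ may depend on $N$, the other parameters are fixed, and sample sizes are rounded down. The source has $m\delta^2=\alpha^{-2\gamma}N^{K/2}$, so $\gamma>0$ and $\epsilon>0$ measure the distance below the thresholds. We take $\epsilon\le1$ without loss of generality, since noise can always be added.

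A *weak solver* satisfies the following for all large sizes.

- For detection, it is correct with probability at least $2/3$ under both the null and the planted distribution.
- For recovery, it outputs $\hat x\in\{\pm1\}^n$ with $|\langle\hat x,x\rangle|\ge\tau n$ with probability at least $\tau$, for some constant $\tau>0$.

A *strong solver* detects correctly, or recovers $x$ exactly (up to sign for even orders), with probability $1-o(1)$, abbreviated w.h.p. We turn weak solvers for a target into strong solvers for the source, for the same task. The results thus hold under any intermediate convention. As usual, reductions may sample Bernoulli, Poisson and Gaussian variables with real parameters.

**Algorithm 1 (Reduction by contraction).**

I. Split the equations of the source into independent folds.

II. From some of the folds, compute weak estimates of products of one or two variables.

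III. In fresh folds, replace those variables by their estimates, and pass the shortened equations to the solver for the target.

## 3 Step I: splitting a single instance

Let $K\ge3$ and $n:=\lfloor N/(2K)\rfloor$. Fix disjoint *blocks* of variables $V,Z,U_0,U_1,\dots,U_{\lfloor K/2\rfloor}$, each of size $n$. The target will use the variables in $V$. Set

$$p:=c_0\,\alpha\,n^{-K/2},$$

where $c_0=c_0(K)\in(0,1)$ is small. In particular, we require that $p\le1$, and that $pn\le1$ whenever $\alpha\le N^{1/2}$. A *fold* contains, independently for each $K$-set $S$, a $\mathrm{Poisson}(p)$ number of independent labels with mean $\delta x_S$.

**Proposition 1 (Splitting into folds).** *Up to total variation error $o(1)$, one instance of $\mathsf S(K,\alpha,\gamma)$ can be converted into $2K+4$ folds that are independent given $x$. The same holds under the null.*

This is classical Poisson thinning. For the technique of selecting a parameter on one fold and analyzing another fold conditionally, see Neufeld et al. (2024) and Ancell et al. (2025).

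## 4 Step II: learning weak estimates of the secret

A *guide* of arity $g\in\{1,2\}$ on a block $U$ consists of a nonempty set $\mathcal E$ of ordered $g$-tuples of distinct elements of $U$, together with values $y:\mathcal E\to[-1,1]$. Its *coverage* $f$ is the fraction of such tuples that lie in $\mathcal E$. Its *accuracy* is

$$\mu:=\frac1{|\mathcal E|}\sum_{I\in\mathcal E}y_I\,x_I .$$

We will see that a guide preserves the distance to the threshold when $f\mu^2\approx n^{-g/2}$. The next result attains this value over a range of coverages, even when $\alpha$ is a constant.

**Proposition 2 (Guides from paths).** *Let $0<\gamma\le1/8$. There are $c_1=c_1(K)>0$ and $\alpha_0=\alpha_0(K,\gamma)$ with the following property. Suppose that $\alpha_0\le\alpha\le N^{1/2}$. Put $h:=\lfloor c_1\alpha^2\rfloor$, and let $L\ge1$ be an integer with $s:=h^L\le n/32$. Then one fold yields, in polynomial time, a guide of arity 2 on any given block $U_i$ such that, w.h.p. under the planted distribution,*

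$$f=\frac{s-1}{n-1},\qquad \mu\ge s^{-1/2}n^{-2\gamma}.$$

When $\alpha$ is a power of $N$, the available values of $s$ are far apart. A further averaging step then gives full coverage.

**Proposition 3 (Guides with full coverage).** *Let $\alpha=N^{K\rho/2}$ with $0<\rho\le1$. There are $C,\gamma_0>0$, depending only on $K$ and $\rho$, such that the following hold for $0<\gamma\le\gamma_0$, in polynomial time and w.h.p. under the planted distribution.*

*(a) Two folds yield a guide of arity 2 on any given block $U_i$, with $f=1$ and $\mu\ge n^{-1/2-C\gamma}$.*

*(b) If $K$ is odd, then such guides on $U_1,\dots,U_{(K-1)/2}$ and one further fold yield a guide of arity 1 on $U_0$, with $f=1$ and $\mu\ge n^{-1/4-C\gamma}$.*

If a construction fails, it returns an arbitrary guide. We need no guarantee under the null.

## 5 Step III: contracting the remaining equations

### 5.1 The distribution of the contracted equations

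Take guides on distinct blocks, with arities $g_i$, coverages $f_i$ and accuracies $\mu_i$. Let $V'$ be another block, and suppose that $j:=K-\sum_i g_i\ge1$. To *contract* a fresh fold, proceed as follows.

1. Keep the equations with $j$ variables in $V'$ and $g_i$ variables in the block of the $i$th guide, for each $i$.
2. Order the variables in each guide's block at random, obtaining tuples $I_i$. Discard the equation unless $I_i\in\mathcal E_i$ for all $i$.
3. Replace $(S,Y)$ by $(S\cap V',Y\zeta)$, where $\zeta$ is a fresh random sign with mean $\prod_i y^{(i)}_{I_i}$.

**Proposition 4 (Contraction).** *Conditional on $x$ and the guides, the output is a $\mathrm{Poisson}(m_j)$ number of independent equations of order $j$ and bias $\beta_j$ on $V'$, where*

$$m_j=\Theta\Big(\alpha n^{K/2}\prod_i f_i\Big),\qquad \beta_j=\delta\prod_i\mu_i .$$

*Under the null, the same holds with $\beta_j=0$.*

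Thus the errors in the guides affect the output only through the number $\beta_j$.

### 5.2 Calling a solver when the bias is unknown

The bias $\beta_j$ is random and unobserved, whereas a solver is only guaranteed to work at one signal strength. We handle this by calling the solver polynomially many times.

**Proposition 5.** *Let $\gamma\le1/(8K)$, and suppose that contractions of separate folds onto $V$ have been computed. Suppose that one of the following holds, with the inequalities valid w.h.p. under the planted distribution.*

*(a) $\mathsf X(k,\rho',\epsilon)$ has a polynomial-time weak solver, where $0<\rho'\le1$, and*

$$m_k\ge n^{k(1+\rho')/2-\epsilon/4},\qquad \beta_k\ge n^{-k\rho'/4-\epsilon/4}.$$

*(b) $\mathsf P(k,\epsilon)$ has a polynomial-time weak solver, and for every $1\le j\le k$ with $k-j$ even,*

$$\beta_j>0,\qquad m_j\ge n^{j-\epsilon/4},\qquad m_j\beta_j^2\ge n^{j/2-\epsilon/2}.$$

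*Then, using at most three further folds, we obtain a polynomial-time strong solver for the source. The exponent of its running time does not depend on $\alpha$.*

## 6 Application to the threshold conjectures

Our main result concerns constant, or slowly vanishing, bias.

**Theorem 1.** *Let $K>k\ge3$ with $K-k$ even, let $0<\epsilon\le1$, and put $\gamma:=\epsilon/(8K)$. Suppose that there is a polynomial-time weak solver for either*

*(a) $\mathsf X(k,\rho',\epsilon)$, where $0<\rho'\le1$ and $k(1+\rho')\le K$; or*

*(b) $\mathsf P(k,\epsilon)$, where $2k\le K$.*

*Then there are constants $\alpha_0$ and $c$ such that, for every sequence $\alpha_0\le\alpha\le N^{o(1)}$, the problem $\mathsf S(K,\alpha,\gamma)$ has a strong solver that runs in time $N^c$ for large $N$.*

In particular, for every sufficiently small constant $\delta$, this solver needs only $\delta^{-2/(1+2\gamma)}N^{K/2}$ equations.

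Let $\mathsf H(K)$ be the hypothesis that the exponent 2 in $\delta^{-2}N^{K/2}$ cannot be lowered at constant noise. That is, there are no $\gamma>0$ and $c$ such that $\mathsf S(K,\alpha,\gamma)$ has a strong solver with running time $N^c$ for every sufficiently large constant $\alpha$. Following Bresler and Harbuzova (2026), let $\mathsf{CONJ}(k,\rho)$ state that $\mathsf X(k,\rho,\epsilon)$ has no polynomial-time solver for any $\epsilon>0$.

**Corollary 1.** *Let $k\ge3$. Put $K=2k$ if $k$ is even, and $K=2k+1$ if $k$ is odd. Then $\mathsf H(K)$ implies $\mathsf{CONJ}(k,\rho)$ for every $\rho\in(0,1]$. It also implies that $\mathsf P(k,\epsilon)$ has no polynomial-time weak solver for any $\epsilon>0$.*

**Remark 1.** It matters that $c$ does not depend on $\alpha$, since constant factors in $m\delta^2$ can be traded for a larger exponent in the running time (see Wein et al., 2019; Mao, 2026). Theorem 1 also allows a hypothesis about polynomial time alone. Fix any one sequence $\alpha\to\infty$ with $\alpha=N^{o(1)}$. Then Corollary 1 holds with $\mathsf H(K)$ replaced by the assumption that $\mathsf S(K,\alpha,\gamma)$ has no polynomial-time strong solver for any $\gamma>0$.

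We next consider sources of positive density.

**Theorem 2.** *Let $K>k\ge3$, where $K$ is odd or $K-k$ is even, and let $0<\rho\le1$. Suppose that, for some $\epsilon>0$, there is a polynomial-time weak solver for either*

*(a) $\mathsf X(k,\rho',\epsilon)$, where $\rho'\le1$ and $k(1+\rho')=K(1+\rho)$; or*

*(b) $\mathsf P(k,\epsilon)$, where $2k\le K(1+\rho)$.*

*Then $\mathsf X(K,\rho,\epsilon')$ has a polynomial-time strong solver for some $\epsilon'>0$.*

For example, $\mathsf{CONJ}(9,1/3)$ implies $\mathsf{CONJ}(8,1/2)$. More generally, whenever $0<\rho<\rho'\le1$ and $(1+\rho')/(1+\rho)$ is rational, part (a) applies to infinitely many pairs of orders. No gap of the form $\rho'>2\rho/(1-\rho)$ is needed.

**Corollary 2.** *Let $K>k\ge3$, where $K$ is odd or $K-k$ is even. If $\mathsf P(k,\epsilon)$ has a polynomial-time weak solver for some $\epsilon>0$, then $\mathsf P(K,\epsilon'')$ has a polynomial-time strong solver for some $\epsilon''>0$.*

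So hardness at order 5 implies hardness at orders 4 and 3. The reductions of Bresler and Harbuzova (2026) reach these two orders from orders 7 and 10, respectively.

## 7 Discussion

The constant-noise threshold for planted XOR implies the conjectured thresholds for tensor PCA and for planted XOR, at every order and every positive density. This holds for both detection and recovery.

Our hypothesis concerns the dependence of the threshold on $\delta$, and Theorem 1 needs at least a large constant times $N^{K/2}$ equations. We do not derive its conclusion from the weaker assumption that $N^{K/2-\epsilon}$ equations are hard. Between two nearby positive densities, Theorem 2(a) covers only the orders that satisfy its identity, so the implication for all orders at once remains open. We also do not reduce an even order to an odd one. Finally, our reductions make many calls to the solver, and we do not know whether one call suffices.

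# Supplement

## S1 Machinery for the proofs

**Lemma S1 (Majority votes).** *Let $X$ be the sum of a $\mathrm{Poisson}(r)$ number of independent signs with mean $\beta\in[0,1)$. Let $\psi$ be the mean of $\operatorname{sign}(X)$, with ties broken at random. Then, for an absolute constant $c>0$,*

$$\psi\ge c\min\{1,\beta r,\beta\sqrt r\},\qquad P(X\le0)\le e^{-r\beta^2/2}.$$

*Proof.* We have $P(X=t)/P(X=-t)=\{(1+\beta)/(1-\beta)\}^t$. Hence

$$\psi=\mathbb E\tanh(|X|\operatorname{artanh}\beta)\ge\mathbb E\tanh(\beta|X|).$$

If $r\le1$, then $P(|X|\ge1)\ge r/e$. Suppose that $r\ge1$. The odd cumulants of $X$ equal $r\beta$ and the even ones equal $r$. So $\mathbb EX^2=r+r^2\beta^2$ and

$$\mathbb EX^4=r+3r^2+4r^2\beta^2+6r^3\beta^2+r^4\beta^4\le5(\mathbb EX^2)^2 .$$

The Paley–Zygmund inequality gives $P(X^2\ge r/2)\ge1/20$. This proves the first claim in both cases. The second follows from $\min_{t\ge0}\mathbb Ee^{-tX}=\exp\{-r(1-\sqrt{1-\beta^2})\}$. ∎

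The next lemma is an instance of the resolution step of Bresler and Harbuzova (2026).

**Lemma S2 (Pairing equations).** *Let $\alpha\le N^{1/2}$ and $d:=2\lfloor c_1\alpha^2\rfloor\ge2$, where $c_1(K)$ is small enough. Let $U\ne Z$ be a block. Up to total variation error $o(1)$, one fold yields a $\mathrm{Poisson}(dn)$ number of independent triples $(a,b,Y)$, with $(a,b)$ uniform on $U^2$ and $\mathbb E[Y\mid a,b,x]=\delta^2x_ax_b$.*

*Proof.* For each $(K-1)$-subset $R$ of $Z$, consider the equations on sets $\{a\}\cup R$ with $a\in U$. Their number is $\mathrm{Poisson}(pn)$, independently over $R$. If there are at least two, choose two in random order, say $(\{a\}\cup R,Y')$ and $(\{b\}\cup R,Y'')$, and output $(a,b,Y'Y'')$.

Given their number, the outputs are independent with the stated law. Since $pn\le1$, that number is binomial with mean at least $\binom n{K-1}(pn)^2/(2e)$. This is at least $4dn$ when $c_1$ is small. So w.h.p. it exceeds an independent $\mathrm{Poisson}(dn)$ variable, and we keep that many triples. ∎

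**Lemma S3 (Expansion).** *Let $d\ge20$ be even. Give each of $n$ vertices $d$ outgoing edges, with independent uniform heads. W.h.p., every set of $u\le n/(16d)$ vertices has at least $du/2$ distinct out-neighbors.*

*Proof.* Reveal the $du$ heads of a fixed set one at a time. Each repeats an earlier head with conditional probability at most $du/n$. So the set fails with probability at most $2^{du}(du/n)^{du/2}=z^{du/2}$, where $z:=4du/n\le1/4$. There are at most $(en/u)^u$ sets, and

$$\frac{en}{u}z^{d/2}\le256\,e\,d^2\,2^{-d}\,\frac un\le\frac un .$$

The total failure probability is at most $\sum_{1\le u\le n/16}(u/n)^u=O(1/n)$. ∎

**Lemma S4 (Averaging).** *Fix $\kappa\in(0,1)$ and $r_0>0$. Let $U$ be a block, $\mathcal C$ a finite set, and $\xi\in\{\pm1\}^{\mathcal C}$. Let $W\in[-1,1]^{U\times\mathcal C}$ be a fixed matrix with at most $s$ nonzero entries per row. Let $B$ have independent entries, where $B_{av}$ is the sum of a $\mathrm{Poisson}(q)$ number of independent signs with mean $\nu x_a\xi_v$, and $\nu>0$. Suppose that $r:=qs\ge r_0$, and that*

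*(i) $\sum_{b,v}W_{bv}x_b\xi_v\ge\vartheta ns$ for some $\vartheta>0$ with $r\nu^2\vartheta^2\ge n^{-1-\kappa/2}$;*

*(ii) $\sum_v\big(\sum_bW_{bv}x_b\big)^2\le n^{2-\kappa}s$; and*

*(iii) $q\nu\,\big|\sum_vW_{bv}\xi_v\big|\le2\sqrt r\log n$ for every $b$.*

*Then w.h.p. the off-diagonal entries of $BW^\top/(\sqrt r\log^2n)$ form a guide with coverage 1 and accuracy at least $\sqrt r\,\nu\vartheta/(2\log^2n)$.*

*Proof.* Put $z:=BW^\top$. Each $z_{ab}$ is compound Poisson, with jumps of size at most 1 and variance at most $r$. Its mean is bounded by (iii). Bernstein's inequality and a union bound give $\max|z_{ab}|\le\sqrt r\log^2n$ w.h.p.

Let $X:=\sum_{a\ne b}z_{ab}x_ax_b$. By (i), $\mathbb EX\ge r\nu\vartheta\,n(n-1)$. By (ii),

$$\operatorname{Var}X=q\sum_{a,v}\Big(\sum_{b\ne a}W_{bv}x_b\Big)^2\le2q\,(n^{3-\kappa}s+ns)\le4rn^{3-\kappa}.$$

So $\operatorname{Var}X/(\mathbb EX)^2=O(n^{-\kappa/2})$, and $X\ge\mathbb EX/2$ w.h.p. ∎

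We also use *Gaussian splitting* (see Brennan et al., 2018; Neufeld et al., 2024). Let $G\sim\mathcal N(t\sqrt D,1)$, and let $G_1,\dots,G_D$ be fresh standard normals with average $\bar G$. Then the $D$ variables $G/\sqrt D+G_i-\bar G$ are independent $\mathcal N(t,1)$.

## S2 Proofs of theoretical results

### S2.1 Proof of Proposition 1

Put $F:=2K+4$, and draw $M\sim\mathrm{Poisson}\big(Fp\binom NK\big)$. For small $c_0$, its mean is at most $m/2$, so $M\le m$ w.h.p. Assign each of the first $M$ equations to one of $F$ folds uniformly at random. With an unlimited supply of equations, Poisson thinning would give exactly the stated law. The two procedures agree when $M\le m$. ∎

### S2.2 Proof of Proposition 2

Condition on $x$. Put $d:=2h$ and $\lambda:=(1-e^{-1})\delta^2$. Since $h\lambda^2=\Theta(\alpha^{-4\gamma})=\Theta(h^{-2\gamma})$, we can choose $\alpha_0$ so that

$$h\ge10,\qquad h^\gamma\ge4,\qquad h\lambda^2\ge h^{-3\gamma},\qquad d\le\lambda^{-2}.\tag{S1}$$

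**The graph.** Apply Lemma S2, and regard each triple $(a,b,Y)$ as a labeled edge from $a$ to $b$. Assign each edge a uniform *slot* in $\{1,\dots,d\}$. The numbers of edges with a given tail and slot are independent $\mathrm{Poisson}(1)$ variables. For each tail and slot, keep one such edge at random if there is any. Otherwise, create an edge with a uniform head and a uniform label.

Let $\Gamma$ record only the heads of the resulting $dn$ edges. It has the law in Lemma S3. For an edge $\omega$ from $a$ to $b$, put $\eta_\omega:=Y_\omega x_ax_b$. Given $\Gamma$, the $\eta_\omega$ are independent signs with mean $\lambda$.

**The guide.** Work on the event in Lemma S3. For $\ell\le L$ we have $h^{\ell-1}\le n/(16d)$. By induction on $\ell$, each vertex reaches at least $h^\ell$ vertices in at most $\ell$ steps.

For each $a$, choose $s-1$ vertices $b\ne a$ that are reachable in at most $L$ steps, and a shortest directed path $P_{ab}$ to each. Make these choices using $\Gamma$ alone. The chosen pairs form $\mathcal E$, which has the stated coverage. Define

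$$y_{ab}:=\lambda^{L-|P_{ab}|}\prod_{\omega\in P_{ab}}Y_\omega .$$

The secret telescopes along the path, so $y_{ab}x_ax_b=\lambda^{L-|P_{ab}|}\prod_{\omega\in P_{ab}}\eta_\omega$. Hence $X:=\sum_{(a,b)\in\mathcal E}y_{ab}x_ax_b$ satisfies

$$\mathbb E[X\mid\Gamma]=n(s-1)\lambda^L\ge\tfrac12\,n(h\lambda)^L.\tag{S2}$$

**The variance.** Terms with edge-disjoint paths are independent given $\Gamma$. Terms with paths $P$ and $P'$ have mixed moment $\lambda^{2L-2|P\cap P'|}$, where the intersection counts edges. Therefore

$$\operatorname{Var}(X\mid\Gamma)\le\lambda^{2L}Q,\qquad Q:=\sum_{P\cap P'\ne\emptyset}\lambda^{-2|P\cap P'|}.$$

Here the sum runs over all pairs of self-avoiding directed paths in $\Gamma$ of length at most $L$.

We bound the unconditional mean of $Q$. A potential edge is a triple (tail, slot, head). Any $u$ distinct potential edges are all present with probability at most $n^{-u}$. Fix the two path lengths, in at most $L^2$ ways. The choices of $P$ have total probability at most $nd^L$.

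Given $P$, choose one shared edge and its position in $P'$. There are at most $L^2$ choices, each of weight $\lambda^{-2}$. Now extend $P'$ from this edge, one edge at a time, forwards and then backwards. Each added edge is of one of two kinds:

- It lies in $P$. There is at most one choice, of weight $\lambda^{-2}$.
- It does not lie in $P$. There are at most $dn$ choices, each of weight $1/n$.

Each step thus contributes at most $\lambda^{-2}+d\le2\lambda^{-2}$, and so

$$\lambda^{2L}\,\mathbb EQ\le L^4n(2d)^L=L^4n(4h)^L.\tag{S3}$$

By Chebyshev's inequality and (S1)–(S3), the probability that the expansion event holds and $X<\frac12\mathbb E[X\mid\Gamma]$ is at most

$$\frac{16L^4}{n}\Big(\frac4{h\lambda^2}\Big)^L\le\frac{16L^4h^{4\gamma L}}n\le16L^4n^{4\gamma-1}.$$

This is $o(1)$, since $L\le\log n$. So w.h.p. $\mu\ge\lambda^L/2\ge\frac12s^{-1/2-3\gamma/2}\ge s^{-1/2}n^{-2\gamma}$. ∎

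### S2.3 Proof of Proposition 3

Below, $O(\gamma)$ hides constants that depend only on $K$ and $\rho$. For part (a), we build $W$ from one fold and $B$ from another, and apply Lemma S4 conditionally on $W$. In each of two cases we show that $r\nu^2\vartheta^2\ge n^{-1-O(\gamma)}$. For small $\gamma$, this gives the second inequality in condition (i), as well as the stated accuracy.

**Part (a) when $K\rho\ge1$.** Let $\mathcal C$ consist of the $M:=\binom n{K-1}$ subsets $R$ of $Z$ of size $K-1$, and put $\xi_R:=x_R$. Let $W_{bR}$ be the first label on $\{b\}\cup R$ in the first fold, or 0 if there is none. Let $B_{aR}$ be the sum of the labels on $\{a\}\cup R$ in the second fold. Take

$$q=p,\qquad\nu=\delta,\qquad s=2pM,\qquad\vartheta=\delta/8,\qquad\kappa=1/2 .$$

Then $r=\Theta(\alpha^2/n)$ is bounded below, and $r\nu^2\vartheta^2=\Theta(\alpha^{-4\gamma}/n)$.

The entries of $W$ are independent, and each is nonzero with probability $\pi\in[p/2,p]$. Since $pM=\Omega(n)$, every row has at most $s$ nonzero entries w.h.p.

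The sum in (i) has mean $nM\pi\delta\ge2\vartheta ns$ and variance at most $nM\pi$. As $nM\pi\delta^2\to\infty$, condition (i) holds w.h.p.

The sum in (ii) has mean at most $M(np+n^2p^2\delta^2)\le ns$, because $p\delta^2\le n^{-K/2}$. So (ii) holds w.h.p. by Markov's inequality.

Finally, Bernstein's inequality gives $|\sum_RW_{bR}\xi_R|\le s\delta+\sqrt s\log n$ for all $b$, w.h.p. The left side of (iii) is then at most $r\delta^2+\sqrt r\log n$. Since $r\delta^4=O(1/n)$, condition (iii) follows.

**Part (a) when $K\rho<1$.** Here $h=\Theta(n^{K\rho})$. Put $L:=\lceil1/(K\rho)\rceil-1\ge1$ and $\kappa:=(1-LK\rho)/2>0$. Then $s:=h^L=\Theta(n^{1-2\kappa})$.

Let $\mathcal C=U$ and $\xi_v=x_v$. Let $W$ be the guide from Proposition 2, extended by zeros. Let $B_{av}$ be the sum of the labels of the triples $(a,v,Y)$ that Lemma S2 produces from the second fold. Take

$$q=d/n,\qquad\nu=\delta^2,\qquad\vartheta=\tfrac12s^{-1/2}n^{-2\gamma}.$$

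Then $r=\Theta(n^{(L+1)K\rho-1})$ is bounded below, and $r\nu^2\vartheta^2=\frac14d\delta^4n^{-1-4\gamma}\ge n^{-1-O(\gamma)}$. Condition (i) follows from Proposition 2.

Since $d$ is a power of $n$ up to constants, all in-degrees of $\Gamma$ are at most $2d$ w.h.p. As $L$ is constant, each column of $W$ then has $O(s)$ nonzero entries. The sum in (ii) is therefore $O(ns^2)$, which is at most $n^{2-\kappa}s$ for large $n$. The left side of (iii) is at most $r\delta^2\le\sqrt r$, since $r\delta^4\le d\delta^4\to0$.

**Part (b).** Contract a fresh fold onto $U_0$, using the $(K-1)/2$ guides from part (a). We apply Proposition 4, whose proof does not use the present result. Each $a\in U_0$ independently receives a $\mathrm{Poisson}(r)$ number of signs with mean $\beta x_a$, where

$$r=\Theta(\alpha n^{K/2-1}),\qquad\beta\ge\delta\,n^{-(K-1)/4-O(\gamma)}.$$

Let $y_a$ be their majority. By Lemma S1, the $y_ax_a$ are independent signs with mean at least $n^{-1/4-O(\gamma)}$. Their average has variance at most $1/n$. For small $\gamma$, it is therefore at least half its mean w.h.p. ∎

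### S2.4 Proof of Proposition 4

The fold being contracted is independent of the guides, given $x$. After step 1, the number of equations is Poisson with mean $p\binom nj\prod_i\binom n{g_i}=\Theta(\alpha n^{K/2})$. Within each equation, the set $S':=S\cap V'$ and the tuples $I_i$ are independent and uniform.

Step 2 multiplies the mean by $\prod_if_i$. It leaves $S'$ uniform and makes each $I_i$ uniform on $\mathcal E_i$, all independently. Hence

$$\mathbb E[Y\zeta\mid S']=\delta x_{S'}\prod_i\mathbb E\big[y^{(i)}_{I_i}x_{I_i}\big]=\delta x_{S'}\prod_i\mu_i .$$

The law of a sign is determined by its mean, and different equations are processed independently. The same calculation applies when $\delta=0$. ∎

### S2.5 Proof of Proposition 5

Condition on $x$ and the guides. Thin each contracted instance into $T:=\lceil\log^2n\rceil$ independent copies. For each copy index, draw a uniform $u\in\{\pm1\}^V$, and multiply every label on a set $S$ by $u_S$. The $T$ copies are now independent, and each has a uniform secret $(x_vu_v)_{v\in V}$.

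We describe a map from one copy to an input for the solver. The map depends on a tuning parameter $w$, whose coordinates range over the multiples of $n^{-k-1}$ in $[0,1]$. It has two properties.

- **(N)** Under the null, for every $w$, its output is within $o(1)$ of the target's null in total variation, uniformly in $w$.
- **(P)** Under the planted distribution, if the assumed inequalities hold, then for some $w$ the joint law of the secret and the output is within $o(1)$ of the target's.

**The map in case (a).** Write $m^*\le n^k$ and $\delta^*$ for the size and bias of the target. Generate $m^*$ equations. Each is, with probability $w$, the next unused equation of the copy. Otherwise, or if none remains, it is a fresh null equation. Property (N) holds exactly.

For (P), put $w^*:=\delta^*/\beta_k\le n^{-3\epsilon/4}$, and round it down to the grid. The demand for equations has mean at most $m^*n^{-3\epsilon/4}$. The supply is Poisson with mean at least $m^*n^{-\epsilon/4}/T$. So the supply suffices w.h.p. The value $w^*$ would give bias exactly $\delta^*$, and rounding costs at most $m^*n^{-k-1}\le1/n$ in total variation.

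**The map in case (b).** Put $\theta:=n^{-k/4-\epsilon}$. The tensor entry at $\iota\in V^k$ must have mean $\theta x_S$, where $S$ is the set of indices that occur an odd number of times in $\iota$. (Here $x$ denotes the secret of the copy.) A given set $S$ of size $j$ arises from $D_j=O(n^{(k-j)/2})$ entries. Put $\theta_j:=\theta\sqrt{D_j}=O(n^{-j/4-\epsilon})$.

Fill the entries with $S=\emptyset$, if any, with standard normals. This is exact under the null, and costs $O(\theta_0)=o(1)$ in total variation otherwise. For $j\ge1$, Gaussian splitting shows that it suffices to produce one independent $\mathcal N(\theta_jx_S,1)$ variable for each $j$-set $S$.

Take the majority of the labels on $S$ in the copy of order $j$. These bits are independent. By Lemma S1 and the assumed inequalities, they have mean $\psi_jx_S$, where

$$\psi_j\ge c\,n^{-j/4-3\epsilon/8}/T\ge\theta_j\log n$$

for large $n$. Keep each bit with probability $w_j$, and otherwise replace it by a uniform sign. The value $w_j^*:=\theta_j\log n/\psi_j$ gives bits $b_S$ with mean $x_S\theta_j\log n$. Rounding to the grid costs $O(1/n)$ in total variation.

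We convert these bits to Gaussians in the manner of Ma and Wu (2015) and Brennan et al. (2018). Draw $g$ as the absolute value of a $\mathcal N(\theta_j,1)$ variable. Then draw a sign $\zeta$ with mean

$$\min\Big\{1,\ \frac{\tanh(\theta_jg)}{\theta_j\log n}\Big\},$$

and output $g\,b_S\,\zeta$. If $g\le\log n$, the sign of the output has conditional mean $x_S\tanh(\theta_jg)$. This is exactly the conditional mean of the sign of a $\mathcal N(\theta_jx_S,1)$ variable with absolute value $g$. Since $P(g>\log n)=n^{-\omega(1)}$, property (P) follows.

Under the null, the bits are uniform for every $w$. Each output then has law $\frac12\mathcal N(\theta_j,1)+\frac12\mathcal N(-\theta_j,1)$, whose $\chi^2$-divergence from $\mathcal N(0,1)$ is $\cosh(\theta_j^2)-1$. The divergence of all the outputs of order $j$ together is at most $\exp(n^j\theta_j^4/2)-1=o(1)$. This proves (N).

**Detection.** For each $w$, run the solver on the $T$ outputs and take a majority vote. Declare "planted" if any $w$ votes that way. Under the null, (N) and Hoeffding's inequality show that a given $w$ votes incorrectly with probability $e^{-\Omega(T)}$. There are at most $(n^{k+1}+1)^k$ values of $w$, so a union bound applies. Under the planted distribution, the value of $w$ in (P) votes correctly w.h.p.

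**Recovery.** Run the solver for all $w$ and all copies, undo the multiplication by $u$, and list the answers and their negatives. By (P), w.h.p. the list contains some $\hat x$ with $\sum_{v\in V}\hat x_vx_v\ge\tau n$. For this candidate, the average of $\hat x_Rx_R$ over the $(K-1)$-subsets $R$ of $V$ is at least $\tau^{K-1}-O(1/n)$.

Using a fresh fold, estimate each $x_v$ with $v\notin V$ by the majority of $Y\hat x_R$ over the equations $(\{v\}\cup R,Y)$ with $R\subset V$. Since $\gamma\le1/(8K)$,

$$p\,\delta^2n^{K-1}=c_0\,\alpha^{-2\gamma}n^{K/2-1}=\Omega(n^{3/8}).\tag{S4}$$

By Lemma S1, all these estimates are correct w.h.p. A second fresh fold, with $Z$ in place of $V$, then recovers the variables in $V$. Doing this for every candidate gives a list of polynomial size that w.h.p. contains $x$.

Output the member $z$ of this list that maximizes $\sum Yz_S$ over a third fresh fold. Suppose that $z\ne\pm x$. Choose $a,b$ with $z_ax_a\ne z_bx_b$. For every $(K-1)$-set $R$ avoiding $a$ and $b$, exactly one of the sets $S=R\cup\{a\}$ and $S=R\cup\{b\}$ has $z_S\ne x_S$. So $z$ and $x$ disagree on at least $\binom{N-2}{K-1}$ sets. This is also true if $z=-x$ and $K$ is odd. By Lemma S1 and (S4), such a $z$ scores at least as well as $x$ with probability $e^{-\Omega(n^{3/8})}$. A union bound completes the proof of correctness.

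The source has at most $N^K$ equations, and the number of calls to the solver does not depend on $\alpha$. So the exponent of the running time does not depend on $\alpha$ either. ∎

### S2.6 Proofs of Theorem 1 and Corollary 1

Take $\alpha_0$ from Proposition 2. Note that $\alpha$, $h$ and $1/\delta$ are all $n^{o(1)}$.

In case (a), put $t:=(K-k)/2$ and $\phi:=k\rho'/(K-k)\in(0,1]$. Choose the largest $L$ with $h^L\le n^\phi/32$, so that $s=n^{\phi-o(1)}$. Build guides on $U_1,\dots,U_t$ by Proposition 2. Since $t\phi=k\rho'/2$, Proposition 4 gives, w.h.p.,

$$m_k=n^{K/2+o(1)}(s/n)^t=n^{k(1+\rho')/2+o(1)},\qquad\beta_k\ge n^{-k\rho'/4-K\gamma-o(1)}.$$

As $K\gamma=\epsilon/8$, Proposition 5(a) applies.

In case (b), take $\phi=1$ instead. The guides then have coverage $n^{-o(1)}$ and accuracy at least $n^{-1/2-2\gamma}$. For each required $j$, contract a separate fold using $(K-j)/2$ guides. Since $K\ge2k\ge2j$,

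$$m_j=n^{K/2+o(1)}\ge n^{j-o(1)},\qquad m_j\beta_j^2\ge n^{j/2-2K\gamma-o(1)}.$$

As $2K\gamma=\epsilon/4$, Proposition 5(b) applies.

For Corollary 1, the stated $K$ has the same parity as $k$ and satisfies $K\ge2k$. So Theorem 1 applies to both targets, and its conclusion contradicts $\mathsf H(K)$. ∎

### S2.7 Proofs of Theorem 2 and Corollary 2

Put $\alpha:=N^{K\rho/2}$, so that $\mathsf S(K,\alpha,\gamma)$ is $\mathsf X(K,\rho,\epsilon')$ with $\epsilon'=\gamma K\rho/2$. To contract to order $j$, use $\lfloor(K-j)/2\rfloor$ guides from Proposition 3(a). If $K-j$ is odd, then $K$ is odd by assumption, and we also use the guide from Proposition 3(b). The guides, the contractions and Proposition 5 together use at most $2K+4$ folds. Proposition 4 gives, w.h.p.,

$$m_j=\Theta\big(n^{K(1+\rho)/2}\big),\qquad\beta_j\ge n^{-\{K(1+\rho)-j\}/4-O(\gamma)}.$$

In case (a), this reads $m_k=\Theta(n^{k(1+\rho')/2})$ and $\beta_k\ge n^{-k\rho'/4-O(\gamma)}$. In case (b), it gives $m_j=\Omega(n^j)$ and $m_j\beta_j^2\ge n^{j/2-O(\gamma)}$. In both cases, Proposition 5 applies when $\gamma$ is small enough.

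For Corollary 2, Theorem 2(b) with $\rho=1$ gives a strong solver for $\mathsf X(K,1,\epsilon')$. Take an instance of $\mathsf P(K,\epsilon'/2)$ in dimension $N$. For each $K$-set, choose one tensor entry indexed by it, split that entry into $\lceil\log^2N\rceil$ independent Gaussians, and take their signs. These labels have a known bias of order $N^{-K/4-\epsilon'/2}/\log N$. Add noise to lower the bias to $N^{-K/4-\epsilon'}$.

Now draw $N^K$ independent uniform $K$-sets, and give each an unused label. Each set is drawn $O(1)$ times in expectation, so w.h.p. no set runs out of labels. The result is within $o(1)$ of $\mathsf X(K,1,\epsilon')$ with the same secret, and the null is mapped to within $o(1)$ of the null. ∎
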